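\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\RS}{\mathrm{R}S}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
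\newcommand{\lie}{\mathfrak{l}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}

\title[Supersingular representations]{On the resolutions of supersingular
representations of $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 11F33}

\begin{document}

\begin{abstract}
Let $\mathbf G$ be a connected reductive group over a finite extension $F$ of
$\Qp$, whose adjoint group is simple of $F$-rank $r\geq1$. We prove that the
irreducible admissible supersingular mod $p$ representations of $\mathbf G(F)$
are not of type $\FP_r$, provided that $F\neq\Qp$ or that the adjoint group is
not in a list of eight groups. For $r=1$ this means that they are not finitely
presented, unless the adjoint group is $\PGL_2$ over $\Qp$.
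\end{abstract}

\maketitle

Every irreducible smooth complex representation of a $p$-adic reductive group
is resolved by a coefficient system of finite-dimensional spaces on the
Bruhat--Tits building (\cite{SSt}). In characteristic $p$, resolutions of finite
type still exist for $\GL_2(\Qp)$, by Breuil's description of the supersingular
representations (\cite{Br}), and Colmez's functor depends on them (\cite{Co}).

For other fields the situation changes. Schraen proved that an irreducible
supersingular representation of $\GL_2(F)$ with a central character is not
finitely presented when $[F:\Qp]=2$ (\cite{Sc}), and Wu extended this to every
finite extension $F\neq\Qp$ (\cite{Wu}). Both proofs combine a criterion of Hu
(\cite{Hu}) with calculations on the tree of $\PGL_2$. For other groups we know
only of neighbouring results. Xu established one direction of Hu's criterion for
$\mathrm U(2,1)$ (\cite{Xu}), and Feng, Lee, Li, McDonald and Reddy showed that
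certain universal supersingular representations of $\GL_n(F)$ are not admissible
(\cite{FLLMR}).

We consider here an arbitrary connected reductive group $\mathbf G$ over a finite
extension $F$ of $\Qp$, for any prime $p$. Put $G=\mathbf G(F)$ and let $Z$ be its
centre. Representations are smooth, over an algebraically closed field $k$ of
characteristic $p$, and \emph{supersingular} means irreducible, admissible and
supersingular. A representation $\Pi$ is \emph{of type $\FP_n$} if there is an
exact sequence
\[
P_n\to\cdots\to P_1\to P_0\to\Pi\to0
\]
in which each $P_i$ is a finite direct sum of compact inductions $\ind_J^G\sigma$,
with $J\supset Z$ open and compact modulo $Z$, and $\sigma$ finite-dimensional.
Type $\FP_1$ is finite presentation. Our main result is the following.

\begin{theoi}\label{theo:main}
Let $\mathbf H$ be an $F$-simple factor of $\mathbf G^{\rm ad}$, of $F$-rank
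$r\geq1$. Then no supersingular representation of $G$ is of type $\FP_r$, except
possibly when $F=\Qp$ and $\mathbf H$ is one of the split groups
\[
\PGL_n\ (2\leq n\leq7),\qquad \mathrm{PGSp}_4,\qquad \mathrm{PGSp}_6 .
\]
\end{theoi}

Outside this list, therefore, no supersingular representation is resolved by a
coefficient system of finite-dimensional spaces on the building. For example, if
$F\neq\Qp$ and $n\geq2$, no supersingular representation of $\GL_n(F)$ is of type
$\FP_{n-1}$. In rank one the only exception is the known one.

\begin{coroi}\label{coro:rankone}
If $\mathbf G^{\rm ad}$ has an $F$-simple factor of $F$-rank one other than
$\PGL_2$ over $\Qp$, then no supersingular representation of $G$ is finitely
presented.
\end{coroi}

This contains the theorems of Schraen and Wu (see Remark~\ref{rema:Hu}). It also
applies to $\mathrm U(2,1)$, even over $\Qp$, and to $\GL_2(D)$ for every
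$p$-adic division algebra $D\neq\Qp$.

The method applies to reducible representations as well. We write $\dim\Pi$ for
the Gelfand--Kirillov dimension of an admissible representation, and $\dim_k$ for
the dimension of a vector space.

\begin{theoi}\label{theo:sub}
Suppose that $\mathbf G^{\rm ad}$ is $F$-simple of $F$-rank $r\geq1$. If an
admissible representation of $G$ of type $\FP_r$ has a supersingular subquotient
$\pi$, then $F=\Qp$, the group $\mathbf G^{\rm ad}$ is split of type $A_r$ or
$C_r$, and $\dim\pi=r$.
\end{theoi}

We leave two questions open. For the seven groups of rank $r\geq2$ listed in
Theorem~\ref{theo:main}, we prove only that a supersingular representation of
type $\FP_r$ would have the least possible dimension $r$. Also, for a simple
group of rank $r\geq2$, we do not decide whether a supersingular representation
can be finitely presented: the obstruction that we find lies in degree $r$.

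Theorem~\ref{theo:sub} comes from two opposite bounds on $\dim\pi$. For the upper
bound, we compare the complex $\RHom_G(\Pi,C_c^\infty(G))$, which lives in degrees
at most $r$, with the derived smooth dual of $\Pi$ (\cite{Ko}, \cite{SS}). When
$\Pi$ is of type $\FP_r$ they differ by parabolically induced representations, and
this forces $\dim\pi\leq r$. The comparison adapts to characteristic $p$ the use
of asymptotics on $G$ made for complex representations by Bezrukavnikov and
Kazhdan (\cite{BK}) and by Bernstein, Bezrukavnikov and Kazhdan (\cite{BBK}). The
lower bound needs no hypothesis on resolutions.

\begin{theoi}\label{theo:dim}
Suppose that $\mathbf G^{\rm ad}$ is $F$-simple of $F$-rank $r\geq1$, and let $\pi$
be an infinite-dimensional irreducible admissible representation of $G$. Then
$\dim\pi\geq r$, and the inequality is strict unless $F=\Qp$ and
$\mathbf G^{\rm ad}$ is split of type $A_r$ or $C_r$.
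\end{theoi}

For split groups over $\Qp$ we actually obtain half the dimension of the minimal
nilpotent orbit (Proposition~\ref{prop:dim}). This is a mod $p$ analogue of the
bound proved for Banach representations by Ardakov and Wadsley (\cite{AW}, see
also \cite{AJ}). In characteristic $p$, Timmins had excluded dimension one for
groups such as $\mathrm{SL}_2(F)$ with $F\neq\Qp$ (\cite{Ti}), and Zhao has
computed the dimension for $\GL_2(F)$ under an annihilation hypothesis
(\cite{Zh}). Our proof borrows the counting argument of Joseph's proof of
Bernstein's inequality for the Weyl algebra. It also needs a quantitative form of
the rigidity of invariant ideals found by Chai (\cite{Cha}) and by Hu, Morra and
Schraen (\cite{HMS}).

The first part of the paper proves these estimates for modules over Iwasawa
algebras. The second part recalls the finiteness conditions and smooth duality,
proves the two bounds, and treats the case $\dim\pi=r$ by means of harmonic
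cochains. Its last section deduces the theorems.

\section{Modules over Iwasawa algebras}

\subsection{Generalities}

Let $V$ be a free $\Zp$-module with basis $e_1,\dots,e_d$. Let $A=k[[V]]$, with
maximal ideal $\m$. We write $[u]\in A$ for the element attached to $u\in V$ and
put $Y_i=[e_i]-1$, so that $A=k[[Y_1,\dots,Y_d]]$.

Let $\Gamma\subset\GL(V)$ be a closed subgroup whose Lie algebra $\lie$ satisfies
\begin{equation}\label{eq:open}
\lie u=V[1/p]\qquad\text{for every nonzero }u\in V.
\end{equation}
Fix a lattice $\lie_0$ of $\lie$ with $\lie_0\subset p^2\End(V)$ and
$\exp(\lie_0)\subset\Gamma$. If $\lie_0u$ contains $p^cV$, then by Nakayama's lemma
so does $\lie_0u'$ for every $u'\in u+p^{c+1}V$. By compactness we can therefore
fix an integer $c\geq0$ such that
\[
\lie_0u\supset p^cV\qquad\text{for every }u\in V\setminus pV.
\]
The $\Qp$-span of $\Gamma e_1$ is stable under $\lie$. After increasing $c$, we may
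thus assume that the $\Zp$-span of $\Gamma e_1$ contains $p^cV$. The constants in
this part depend only on these data and, in \S\ref{sec:heis}, on the integer $m$.

\subsection{Approximation by characters}

The next lemma is an effective version of the argument of Kaplansky for the
non-archimedean Stone--Weierstrass theorem (\cite{Ka}).

\begin{lemm}\label{lemm:SW}
There is a constant $C$ with the following property. Let $O$ be a complete
discrete valuation ring containing $k$, with real-valued valuation $v$. Let
$y:V\to O^\times$ be a continuous character with $\min_u v(y(u)-1)=1$, and let
$\mathcal A$ be the $O$-span of the functions $\chi_a:u\mapsto y(au)$, for
$a\in\lie_0$. For every $j\geq1$ there exist an open subgroup $V'\subset p^jV$, a
function $\varphi:V\to O$ whose reduction is the characteristic function of $V'$,
and an element $b\in O$, such that $b\varphi\in\mathcal A$ and $v(b)\leq p^{Cj^2}$.
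\end{lemm}

\begin{proof}
Note that $\mathcal A$ is a ring, and that it is stable under translations. Put
$\nu(u)=\min_{a\in\lie_0}v(\chi_a(u)-1)$. Since $O$ has characteristic $p$, we have
$p^i\leq\nu(u)\leq p^{i+c}$ for $u\in p^iV\setminus p^{i+1}V$. The sets
$V_\rho=\{u:\nu(u)>\rho\}$ are subgroups. Take $\rho=p^{j+c}$ and $V'=V_\rho$. Then
\[
p^{j+c+2}V\subset V_{2\rho}\subset V'\subset p^jV,
\]
so $N=[V:V_{2\rho}]$ is at most $p^{d(j+c+2)}$. Let $\nu_1>\dots>\nu_s$ be the values
of $\nu$ outside $V'$. They define a strictly increasing chain of subgroups
containing $V'$, so $s\leq d(j+c+2)$.

Let $w$ run over representatives of the cosets of $V_{2\rho}$ outside $V'$. Write
$\nu(w)=\nu_{i(w)}$, choose $\chi=\chi_a$ with $v(\chi(w)-1)=\nu(w)$, and put
\[
\varphi_w(u)=\frac{\chi(w)-\chi(u)}{\chi(w)-1}=1-\frac{\chi(u)-1}{\chi(w)-1}.
\]
The valuation of $\varphi_w(u)$ is always at least $-\rho$. It is at least $0$ if
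$\nu(u)\geq\nu(w)$, and it exceeds $\rho$ if $u\in w+V_{2\rho}$. On $V'$ the function
$\varphi_w$ reduces to $1$. Define
\[
\varphi=\prod_w\varphi_w^{N^{i(w)}}.
\]
This function reduces to $1$ on $V'$. Suppose that $u\notin V'$ and $\nu(u)=\nu_i$.
The representative of $u$ contributes more than $\rho N^i$ to $v(\varphi(u))$. The
other factors with $i(w)\geq i$ are integral at $u$. There are at most $N$ remaining
factors, and each contributes at least $-\rho N^{i-1}$. Hence $v(\varphi(u))>0$.
Finally, the product $b$ of all the denominators satisfies $b\varphi\in\mathcal A$ and
$v(b)\leq\rho N^{s+1}\leq p^{Cj^2}$.
\end{proof}

\subsection{Invariant ideals}

\begin{prop}\label{prop:ideal}
Suppose that $d\geq2$. There are constants $\varepsilon,\eta>0$ such that the
following holds for every large enough integer $H$. If $J\subset A$ is an open
$\Gamma$-stable ideal with $\m^H\not\subset J$, then $J$ contains no nonzero
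polynomial $f\in k[Y_1,Y_2]$ such that
\[
\deg_{Y_1}f\leq\varepsilon H\qquad\text{and}\qquad
\deg_{Y_2}f<\exp\bigl(\eta\sqrt{\log H}\bigr).
\]
\end{prop}

\begin{proof}
As $A$ is regular local of dimension $d$, the Brian\c con--Skoda theorem says that
$J$ contains the integral closure of $J^d$ (\cite[\S13.3]{HS}). Take
$f_0\in\m^H\setminus J$. By the valuative criterion for integral dependence
(\cite[\S6.8]{HS}), there is a discrete valuation $v$ of $\mathrm{Frac}(A)$,
nonnegative on $A$, such that $v(f_0)<d\,v(J)$. Since $J$ is open, $v(\m)>0$. We
normalize $v$ by $v(\m)=1$, so that $v(J)>H/d$.

The closed subgroup $\{u:v([u]-1)>p^c\}$ does not contain $p^cV$, so it does not
contain $\Gamma e_1$. After composing $v$ with an element of $\Gamma$, we may
therefore assume that $v(Y_1)\leq p^c$. Let $O$ be the completed valuation ring, and
let $y(u)\in O$ be the image of $[u]$.

Put $\varepsilon=1/(2dp^c)$ and let $n$ be the largest integer with
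$p^{2n}\leq H/(2d)$. For large $H$ we have $n>c$. Let $f\in J$ be a nonzero
polynomial in $Y_1,Y_2$ with $\deg_{Y_1}f\leq\varepsilon H$. Write $f=Y_1^sg$ with $g$
prime to $Y_1$, and expand $g$ as a finite sum $\sum_ug_u[u]$ with $g_u\in k$.

For $a\in\lie_0$, the element $\gamma=\exp(p^na)$ of $\Gamma$ satisfies
$\gamma u\in u+p^nau+p^{2n}V$. Hence $v(\gamma Y_1)=v(Y_1)$, and
\[
v(\gamma g)>H/d-\varepsilon Hp^c\geq p^{2n},\qquad
v\bigl(y(\gamma u)-y(u)y(au)^{p^n}\bigr)\geq p^{2n}.
\]
Let $\mathcal A$ be the ring of Lemma~\ref{lemm:SW} for the character $y^{p^n}$ and
the valuation $p^{-n}v$. The two inequalities show that the $O$-linear form
\[
\Lambda(\varphi)=\sum_ug_u\,y(u)\varphi(u)
\]
satisfies $v(\Lambda(\varphi))\geq p^{2n}$ for all $\varphi\in\mathcal A$.

Let $j\geq1$ be such that $p^j>\deg_{Y_2}f$, and take $V'$, $\varphi$, $b$ as in the
lemma. The polynomial $g$ contains a monomial $Y_2^i$ with $i<p^j$. Its image in
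$k[V/p^jV]$ is therefore nonzero, and so is its image in $k[V/V']$. Thus $\Lambda$
takes a unit value on some translate of $\varphi$. It follows that
\[
p^{2n}\leq v(b)\leq p^{n+Cj^2},
\]
that is, $n\leq Cj^2$. Consequently $\deg_{Y_2}f\geq p^j$ whenever $j\geq1$ and
$Cj^2<n$. Since $n$ grows like $\log H$, this proves the proposition.
\end{proof}

\subsection{The case of a Heisenberg group}\label{sec:heis}

Put $q=[e_1]$ and fix $m\geq0$. Let $W$ be an $A$-module of finite length with
$A$-linear automorphisms $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_m$ satisfying
\begin{equation}\label{eq:heis}
\alpha_i\alpha_j=\alpha_j\alpha_i,\qquad\beta_i\beta_j=\beta_j\beta_i,\qquad
\alpha_i\beta_j=q^{\delta_{ij}}\beta_j\alpha_i .
\end{equation}

\begin{prop}\label{prop:heis}
There is a constant $\kappa>0$ such that, if $H$ is large enough and
$Y_1^HW\neq0$, then
\[
\dim_kW\geq\kappa H^{m+1}(\log H)^{-m}.
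\]
If moreover $d\geq2$ and the annihilator of $W$ in $A$ is $\Gamma$-stable, then
\[
\dim_kW\geq\kappa H^{m+1}(\log H)^{-m}\exp\bigl(\kappa\sqrt{\log H}\bigr).
\]
\end{prop}

\begin{proof}
For the first assertion put $\varepsilon=E=1$. For the second, take $\varepsilon$ and
$\eta$ from Proposition~\ref{prop:ideal} and put
$E=\lceil\exp(\eta\sqrt{\log H})\rceil$. Let $h=\lfloor\varepsilon H/3\rfloor$, and let
$\mathcal P$ be the span of the monomials $Y_1^iY_2^j$ with $i<h$ and $j<E$. In both
cases no nonzero element of $Y_1^{2h}\mathcal P$ kills $W$.

Let $D=p^s$ be the largest power of $p$ with $(2m+1)sD\leq h$. It is of the order of
$H/\log H$. For $u\in\{0,\dots,D-1\}^{2m}$ put
\[
x^u=\alpha_1^{u_1}\cdots\alpha_m^{u_m}\beta_1^{u_{m+1}}\cdots\beta_m^{u_{2m}}.
\]
Let $W'=Y_1^hW$. We claim that if $\sum_uf_ux^u$ kills $W'$, with $f_u\in\mathcal P$,
then all the $f_u$ vanish.

Conjugation by the $\beta_i^{-1}$ and by the $\alpha_i$ gives $A$-linear operators
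$c_1,\dots,c_{2m}$ on $\End_A(W')$ such that $c_i(x^u)=q^{u_i}x^u$. Fix $u$ and apply
the operator
\[
\prod_{i=1}^{2m}\ \prod_{0\leq j<D,\ j\neq u_i}(c_i-q^j)
\]
to the relation. Only the term of index $u$ survives, multiplied by
$\prod_{i,j}(q^{u_i}-q^j)$. If $p^l$ is the exact power of $p$ dividing $u_i-j$, then
$q^{u_i}-q^j$ is a unit times $Y_1^{p^l}$. For fixed $i$ and $l<s$ this happens for at
most $D/p^l$ values of $j$. The multiplier therefore divides $Y_1^{2msD}$, hence
$Y_1^h$. So $Y_1^{2h}f_u$ kills $W$, and $f_u=0$ as claimed.

All these endomorphisms of $W'$ commute with $Y_1$. As a $k[Y_1]$-module, $W'$ needs
one generator for each Jordan block of $W$ of size greater than $h$, so at most
$\dim_kW/h$ generators. Hence
\[
hED^{2m}\leq\dim_k\End_{k[Y_1]}(W')\leq(\dim_kW)^2/h .
\]
This gives $\dim_kW\geq hD^m\sqrt E$, which proves both assertions.
\end{proof}

\section{Applications to representations of reductive groups}

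Until \S\ref{sec:proof}, the group $\mathbf G$ is simply connected and almost
$\Qp$-simple over $\Qp$, of $\Qp$-rank $r\geq1$. It need not be absolutely almost
simple, so Weil restrictions are allowed. We put $G=\mathbf G(\Qp)$ and write $\g$
for its Lie algebra, which is simple over $\Qp$.

Let $T$ be a maximal split torus and $M$ its centralizer. Let $\Phi$ be the relative
root system, $\Delta$ a basis of $\Phi$, and $\theta$ the highest root. Let $X$ be the
Bruhat--Tits building and $K$ the stabilizer of a special vertex of the apartment of
$T$. The building is a contractible simplicial complex of dimension $r$. The group
$G$ preserves types, is transitive on chambers, and has compact open stabilizers. We
orient the simplices by ordering the types.

Fix a lattice $\g_0\subset\g$ which is the sum of its intersections with the weight
spaces of $T$. We take it so small that $[\g_0,\g_0]\subset p^2\g_0$, that its elements
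are matrices divisible by $p^2$ in a faithful representation, and that
$\exp(\g_0)\subset K$. The groups $K_n=\exp(p^n\g_0)$ are uniform and normal in $K_0$.
They have an Iwahori decomposition with respect to each standard parabolic subgroup.

\subsection{Representations of type $\FP_r$}

\begin{defi}
Let $L$ be a $p$-adic reductive group. A representation $\Pi$ of $L$ satisfies
$(\mathrm C_n)$ if $\varinjlim\Ext^i_L(\Pi,E_\lambda)=0$ for all $i\leq n$ and all
filtered systems of representations with $\varinjlim E_\lambda=0$. We call an object
$\Pi$ of the bounded derived category $D^b(L)$ \emph{compact} if all the functors
$\Ext^i_L(\Pi,-)$ commute with filtered colimits of representations.
\end{defi}

The first condition is modelled on a criterion of Bieri and Eckmann (\cite{BE}). If
$J$ is compact open and $\sigma$ is finite-dimensional, then
$\Ext^i_L(\ind_J^L\sigma,-)=H^i(J,\sigma^*\otimes-)$, so $\ind_J^L\sigma$ is compact. By
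dimension shifting, a representation of $G$ of type $\FP_n$ satisfies $(\mathrm C_n)$.

A \emph{finite system} $\cV$ in a representation $\Pi$ of $G$ is a family of
finite-dimensional subspaces $V_\tau\subset\Pi$, indexed by the simplices of $X$, such
that $gV_\tau=V_{g\tau}$, and $V_\tau\subset V_{\tau'}$ whenever $\tau'$ is a face of
$\tau$. Its chain complex has terms $\Ch_i(\cV)=\bigoplus_{\dim\tau=i}V_\tau$. These are
finite sums of compact inductions of finite-dimensional representations.

\begin{lemm}\label{lemm:retract}
If $\Pi$ satisfies $(\mathrm C_r)$, then it is a direct summand in $D^b(G)$ of
$\Ch_\bullet(\cV)$ for some finite system $\cV$ in $\Pi$. In particular, $\Pi$ is
compact.
\end{lemm}

\begin{proof}
The chain complex $\Ch_\bullet(\Pi)$ of $X$ with constant coefficients $\Pi$ is a
resolution of $\Pi$. It is the filtered union of the subcomplexes $\Ch_\bullet(\cV)$.
Indeed, we may prescribe finitely many vectors on the faces of one chamber, and
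generate the spaces $V_\tau$ under the compact stabilizers by descending induction on
$\dim\tau$.

The quotients $Q_\cV=\Ch_\bullet(\Pi)/\Ch_\bullet(\cV)$ thus have homology in degrees
$0,\dots,r$, with colimit zero. The group $\Hom_{D^b(G)}(\Pi,Q_\cV)$ has a functorial
filtration by subquotients of the groups $\Ext^i_G(\Pi,H_i(Q_\cV))$, for
$0\leq i\leq r$. By $(\mathrm C_r)$ its colimit is zero. So for some $\cV$ the
isomorphism $\Pi\simeq\Ch_\bullet(\Pi)$ becomes zero in $Q_\cV$, and it then factors
through $\Ch_\bullet(\cV)$.
\end{proof}

\subsection{Smooth duality and supersingular representations}\label{sec:dual}

For an admissible representation $\Pi$ of $G$, the integer $\dim\Pi$ is the dimension
of the finitely generated $k[[K_0]]$-module $\Pi^\vee$. The dimension of an extension
is the maximum of the dimensions of its two terms, and (\cite[\S2]{EP})
\begin{equation}\label{eq:growth}
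\dim_k\Pi^{K_n}=O(p^{n\dim\Pi}).
\end{equation}

For a $p$-adic reductive group $L$, let $D^b_{\rm adm}(L)$ be the category of bounded
complexes with admissible cohomology. The derived smooth dual is
$\RS=\mathrm R\underline{\Hom}(-,k)$. Its cohomology groups are
$S^i(\Pi)=\varinjlim_J\Ext^i_J(\Pi,k)$, where $J$ runs over the compact open subgroups.
We use the following results, in which $P=LN$ is a parabolic subgroup of $G$.

\begin{enumerate}
\item[(a)] The functor $\RS$ preserves $D^b_{\rm adm}$, and
$\RS\circ\RS\simeq\mathrm{id}$ on this category (\cite[\S3]{SS}).
\item[(b)] If $\Pi$ is admissible, then $\dim S^i(\Pi)\leq i$, and $S^i(\Pi)=0$ for
$i>\dim\Pi$ (\cite[\S3]{Ko}).
\item[(c)] There is a character $\chi_P$ such that
$S^i(\Ind_P^G\sigma)\simeq\Ind_P^G(S^{i-\dim G/P}(\sigma)\otimes\chi_P)$ for every
admissible representation $\sigma$ of $L$ (\cite[\S4]{Ko}).
\item[(d)] The functor $\Ind_P^G:D(L)\to D(G)$ has a left adjoint $\mathrm L(N,-)$,
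which sends $D^b_{\rm adm}(G)$ to $D^b_{\rm adm}(L)$. This is
\cite[Theorems A, B, C]{He}, since a bounded complex is globally admissible exactly
when its cohomology is admissible (\cite{SS}).
\item[(e)] For any connected reductive group, an irreducible admissible
representation is supersingular if and only if it is not a subquotient of any
$\Ind_P^G\sigma$ with $P\neq G$ and $\sigma$ irreducible admissible
(\cite[Theorem 5]{AHHV}).
\end{enumerate}

The next lemma also holds for any connected reductive group.

\begin{lemm}\label{lemm:ss}
If $P\neq G$ and $\sigma$ is an admissible representation of $L$, then
$\Ind_P^G\sigma$ has no supersingular subquotient.
\end{lemm}

\begin{proof}
Let $\Pi_1/\Pi_2$ be an irreducible subquotient. Admissible representations are
artinian, so there is a minimal $\sigma_1\subset\sigma$ such that
$\Pi_1\cap\Ind_P^G\sigma_1$ contains some $f\notin\Pi_2$. By minimality the values of
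$f$ generate $\sigma_1$. Since $G/P$ is compact, $\sigma_1$ is finitely generated, and so
it has a maximal proper subrepresentation $\sigma_2$. Then
$\Pi_1\cap\Ind_P^G\sigma_2\subset\Pi_2$, and $\Pi_1/\Pi_2$ is a subquotient of
$\Ind_P^G(\sigma_1/\sigma_2)$. We conclude by (e).
\end{proof}

Let $\cE$ be the triangulated subcategory of $D^b_{\rm adm}(G)$ generated by the
representations $\Ind_P^G\sigma$ with $P\neq G$ and $\sigma$ admissible. It is stable
under $\RS$ by (a) and (c). By the lemma, the cohomology of an object of $\cE$ has no
supersingular subquotient.

Supersingular representations of $G$ are infinite-dimensional. Indeed, the kernel of
a finite-dimensional representation $\pi$ is open and normal. It therefore contains
the unipotent radical of a minimal parabolic subgroup $P$, and $\pi$ embeds in
$\Ind_P^G(\pi|_M)$.

\subsection{A lower bound for the dimension}

By \cite[Th\'eor\`eme 7.2]{BT}, the group $\mathbf G$ contains a split subgroup with
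maximal torus $T$ and root system $\Phi'=\{\gamma\in\Phi:2\gamma\notin\Phi\}$. Let $\g'$
be its Lie algebra. The system $\Phi'$ is irreducible of rank $r$, with highest root
$\theta$. Let $h^\vee$ be its dual Coxeter number. The coroot $\theta^\vee$ defines a
grading
\[
\g=\g(-2)\oplus\g(-1)\oplus\g(0)\oplus\g(1)\oplus\g(2),\qquad\g(2)=\g_\theta,
\]
and a similar grading of $\g'$, for which $\dim\g'(1)=2h^\vee-4$. Put
$d=\dim_{\Qp}\g_\theta$.

\begin{prop}\label{prop:dim}
Let $\pi$ be an infinite-dimensional irreducible admissible representation of $G$. If
$d=1$, then $\dim\pi\geq1+\frac12\dim\g(1)$. If $d\geq2$, then $\dim\pi\geq h^\vee$. In
particular $\dim\pi\geq r$, with strict inequality unless $\mathbf G$ is split of type
$A_r$ or $C_r$.
\end{prop}

\begin{proof}
Let $(e,h,e')$ be an $\mathfrak{sl}_2$-triple of $\g'$ attached to $\theta$, and let $B$ be
the Killing form. The map $\mathrm{ad}(e'):\g(1)\to\g(-1)$ is bijective, so the
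alternating form $B(e',[x,y])=B([e',x],y)$ on $\g(1)$ is nondegenerate. The same
argument applies to $\g'$. Take a symplectic basis of $\g(1)$ if $d=1$, and of $\g'(1)$
if $d\geq2$. After scaling, we obtain elements $a_1,\dots,a_m,b_1,\dots,b_m$ of
$\g_0\cap\g(1)$ and a nonzero $e_1\in\g_0\cap\g_\theta$ such that
\[
[a_i,a_j]=[b_i,b_j]=0,\qquad[a_i,b_j]=\delta_{ij}e_1 .
\]
Here $m=\frac12\dim\g(1)$ if $d=1$, and $m=h^\vee-2$ if $d\geq2$.

Complete $e_1$ to a basis of a lattice $V\subset\g_0\cap\g_\theta$, which we identify
with the group $\exp(V)$. Let $\Gamma\subset\GL(V)$ be the image of the stabilizer of $V$
in $K_0\cap M$. We check \eqref{eq:open}. By the graded Jacobson--Morozov theorem, a
nonzero $u\in\g_\theta$ belongs to an $\mathfrak{sl}_2$-triple $(u,h_u,u')$ with
$h_u\in\mathrm{Lie}(M)$. The element $h_u$ comes from a cocharacter centralizing $T$, so
it lies in $\mathrm{Lie}(T)$ by maximality of $T$. It therefore acts by $-2$ on
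$\g_{-\theta}$, and $\mathrm{ad}(u):\g_{-\theta}\to\mathrm{Lie}(M)$ is injective.
Transposing with respect to $B$ gives $[\mathrm{Lie}(M),u]=\g_\theta$, as required.

The group $K_0$ acts on $W=\pi^{K_n}$. The operators $\alpha_i=\exp(a_i)$ and
$\beta_i=\exp(b_i)$ commute with $V$ and satisfy \eqref{eq:heis}. The annihilator of $W$
in $k[[V]]$ is $\Gamma$-stable.

The kernel of $\pi$ is a closed normal subgroup. It is not open, since $\pi$ is
admissible and infinite-dimensional, so its Lie algebra is zero. Hence there are
integers $n_0,j$ and a vector $v\in\pi^{K_{n_0}}$ that is not fixed by $\exp(p^je_1)$.
Put $t=\theta^\vee(p)$. Then $t^iv$ is fixed by $K_{n_0+2i}$ and is not fixed by
$\exp(p^{j+2i}e_1)$. For $n=n_0+2i$ and $H=p^{j+2i}$, with $i$ large, this says that
$Y_1^HW\neq0$.

We now compare Proposition~\ref{prop:heis} with \eqref{eq:growth} as $i\to\infty$. This
gives $\dim\pi\geq m+1$. If $d\geq2$ the inequality is strict, because
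$\exp(\kappa\sqrt{\log H})$ grows faster than every power of $\log H$. Since $\dim\pi$ is
an integer, the first two assertions follow.

Finally, $h^\vee-1\geq r$, with equality only in types $A_r$ and $C_r$. So
$\dim\pi\geq r$, and equality forces $d=1$, $\g(1)=\g'(1)$, and $\Phi'$ of type $A_r$ or
$C_r$. In that case $\g'$ contains every $\g(j)$ with $j\neq0$. The subalgebra generated
by these spaces is a nonzero ideal of $\g$, so $\g=\g'$.
\end{proof}

\subsection{Functions at infinity}

For a standard Levi subgroup $L$, possibly equal to $G$, let $\cC(L)$ be the space of
functions $L\to k$ that are bi-invariant under some compact open subgroup. There is no
condition on supports. It is a representation of $L\times L$, with
$((g,h)f)(x)=f(g^{-1}xh)$. We always form $\Hom_L(\Pi,-)$ and $\Ext^i_L(\Pi,-)$ with
respect to the second factor, and let the first factor act on the result.

\subsubsection{Uniformly smooth functions}

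A representation $E$ of $L\times L$ is the filtered union of its subspaces
$E^{J\times1}$, for $J$ compact open. So $\Ext^i_L(\Pi,E)$ is smooth when $\Pi$ is
compact. If $E$ is injective, then each $E^{J\times1}$ is an injective representation of
$L$. It follows that, for a compact representation $\Pi$, the right derived functor
\[
\RHom_L(\Pi,-):D^+(L\times L)\to D^+(L)
\]
has cohomology $\Ext^i_L(\Pi,-)$. The use of Lazard's theorem in the next lemma is
close to that in \cite{So}.

\begin{lemm}\label{lemm:unif}
If $\Pi\in D^b(L)$ is compact, then $\Ext^i_L(\Pi,\cC(L))\simeq S^i(\Pi)$ as
representations of $L$. If moreover $\Pi$ is a representation, then
$\RHom_L(\Pi,\cC(L))\simeq\RS(\Pi)$.
\end{lemm}

\begin{proof}
Let $k\to\cI^\bullet$ be an injective resolution. Let $\cC^j$ be the space of functions
$L\to\cI^j$ that are smooth for the action $((g,h)f)(x)=g\cdot f(g^{-1}xh)$ of
$L\times L$. Put $J_n=K_n\cap L$. Then
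\[
H^b\bigl((\cC^\bullet)^{J_n\times J_n}\bigr)
=\prod_{x\in J_n\backslash L/J_n}H^b(J_n\cap xJ_nx^{-1},k).
\]
The group $J_n\cap xJ_nx^{-1}$ is the exponential of the intersection of the two
corresponding lattices. It is therefore uniform, and its subgroup of $p$-th powers is
$J_{n+1}\cap xJ_{n+1}x^{-1}$. The cohomology of a uniform group is generated in degree
one (\cite[V.2.2]{La}), so the transition map from $n$ to $n+1$ is zero for $b>0$. Thus
$\cC^\bullet$ is a resolution of $\cC(L)$.

We have $(\cC^j)^{J_n\times1}=\Ind_{J_n}^L\cI^j$, which is injective. Compactness and
Frobenius reciprocity show that $\Ext^*_L(\Pi,\cC(L))$ is the cohomology of
\[
\varinjlim_n\Hom^\bullet_L(\Pi,\Ind_{J_n}^L\cI^\bullet)
=\varinjlim_n\Hom^\bullet_{J_n}(\Pi,\cI^\bullet)
=\underline{\Hom}^\bullet(\Pi,\cI^\bullet).
\]
This identification is evaluation at $1$, and it is $L$-equivariant. If $\Pi$ is a
representation, the $\cC^j$ are acyclic for $\Hom_L(\Pi,-)$ and the complex on the left
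is $\Hom_L(\Pi,\cC^\bullet)$. This gives the second assertion.
\end{proof}

\subsubsection{Germs at infinity}

Let $\mu_M:M\to X_*(T)\otimes\mathbb R$ be the homomorphism such that
$|\gamma(t)|=p^{\langle\gamma,\mu_M(t)\rangle}$ for $t\in T$ and $\gamma\in\Phi$. The Cartan
decomposition of $L$ defines a function $\mu_L$ on $L$. It is bi-invariant under
$K\cap L$, and it equals $\mu_M(t)$ at every $t\in M$ such that $\mu_M(t)$ is
$L$-dominant. Recall that $\mu_L(gxh)-\mu_L(x)$ is bounded independently of $x\in L$ when
$g$ and $h$ stay in a compact subset of $L$.

Let $I\subset\Delta$ be nonempty. Let $P=LN$ be the standard parabolic subgroup such
that $I$ is the set of simple roots occurring in $N$, and let $P^-=LN^-$ be its
opposite. For $R\in\mathbb R$ put
\begin{align*}
G_{I,R}&=\{x\in G:\langle\alpha,\mu_G(x)\rangle\geq R\text{ for all }\alpha\in I\},\\
L_R&=\{l\in L:\langle\alpha,\mu_L(l)\rangle\geq R\text{ for all }\alpha\in I\}.
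\end{align*}
For $R\geq0$ we have $\mu_L=\mu_G$ on $L_R$, and $G_{I,R}=KL_RK$. Moreover, since $M/T$
is compact, the operators $\Ad(l^{-1})|_{\n}$ and $\Ad(l)|_{\n^-}$ have norm $O(p^{-R})$,
uniformly for $l\in L_R$. Here $\n$ and $\n^-$ are the Lie algebras of $N$ and $N^-$.

Let $\cC_I$ be the quotient of $\cC(G)$ by the functions that vanish on some $G_{I,R}$.
Let $\cQ$ be the quotient of $\cC(L)$ by the functions that vanish on some $L_R$. They
are representations of $G\times G$ and of $L\times L$ respectively. The alternating
restriction maps give an exact sequence of representations of $G\times G$:
\begin{equation}\label{eq:cech}
0\to C_c^\infty(G)\to\cC(G)\to\bigoplus_{|I|=1}\cC_I\to\bigoplus_{|I|=2}\cC_I
\to\cdots\to\cC_\Delta\to0 .
\end{equation}
To see this, fix $R$ and partition $G$ according to the set of $\alpha$ such that
$x\in G_{\{\alpha\},R}$. The parts are $K$-bi-invariant and finite in number. The part on
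which this set is empty is compact. On each other part, the complex of restrictions is
the augmented cochain complex of a simplex, which is exact. It remains to take the
colimit over $R$.

The following lemma is a form of the description of $G$ at infinity in \cite{BK}. We
include a proof.

\begin{lemm}\label{lemm:germs}
There is an isomorphism $\cC_I\simeq\Ind_{P\times P^-}^{G\times G}\cQ$.
\end{lemm}

\begin{proof}
Let $f\in\cC(G)$, $n\in N$ and $n'\in N^-$. For $R$ large and $l\in L_R$, the elements
$l^{-1}nl$ and $ln'l^{-1}$ are close to $1$, so $f(nl)=f(l)=f(ln')$. Restriction to $L$
is therefore a $(P\times P^-)$-equivariant map $\cC_I\to\cQ$. By Frobenius reciprocity
it induces a map $f\mapsto\Psi_f$ to the induced representation, where $\Psi_f(g,h)$ is
the class of the function $l\mapsto f(glh^{-1})$.

If $\Psi_f=0$, then the finitely many $(K\times K)$-translates of $f$ all vanish on some
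$L_R$. So $f$ vanishes on $G_{I,R}$. This proves injectivity.

Let $\varphi\in\cC(L)$. Let $J=K_n=J^-J_LJ^+$, with $n$ so large that $\varphi$ is
bi-invariant under $J_L=J\cap L$. There is a unique $(J\times J)$-invariant element of
the induced representation that is supported in $JP\times JP^-$ and whose value at
$(1,1)$ is the class of $\varphi$. As $\varphi$ and $n$ vary, these elements generate the
induced representation. It suffices to show that they are in the image.

Choose $R\geq0$ such that $l^{-1}J^+l\subset J^+$ and $lJ^-l^{-1}\subset J^-$ for all
$l\in L_R$. For such $l$ we have $JlJ=J^-J_LlJ_LJ^+$, hence $JlJ\cap L=J_LlJ_L$. We may
therefore define $f\in\cC(G)$ by $f(jlj')=\varphi(l)$ for $l\in L_R$ and $j,j'\in J$, and
by $f=0$ outside $JL_RJ$. Only the support of $\Psi_f$ remains to be checked.

Suppose that $\Psi_f(g,h)\neq0$. For every $i\geq0$ there is then an equality
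\[
gl_ih^{-1}=j_il_i'j_i',\qquad l_i\in L_i,\quad l_i'\in L_R,\quad j_i,j_i'\in J.
\]
Since $\mu_G(l_i')-\mu_G(l_i)$ is bounded, we have $l_i'\in L_{R_i}$ with $R_i\to\infty$.
Passing to a subsequence, we may assume that $j_i\to j$ and $j_i'\to j'$.

Consider the line $\ell=\bigwedge^{\dim\n}\n$ in $\bigwedge^{\dim\n}\g$. Its stabilizer is
$P$, which acts on it by a character $\chi$. The algebraic subrepresentation $E$ that it
generates is $\ell\oplus\n^-E$. The weights of $\n^-E$ are obtained from that of $\ell$ by
subtracting nonempty sums of roots of $N$. By the Cartan decomposition of $L$, both
$\chi(l_i)^{-1}l_i$ and $\chi(l_i')^{-1}l_i'$ converge in $\End(E)$ to the projection $e$
onto $\ell$. Hence $geh^{-1}$ and $jej'$ are proportional. Comparing their images gives
$g\in jP$. The same argument, applied to the inverse equalities and to $\n^-$, gives
$h\in j'^{-1}P^-$.
\end{proof}

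\subsubsection{Comparison of the two duals}

\begin{prop}\label{prop:compare}
Let $\Pi$ be an admissible representation of $G$ satisfying $(\mathrm C_r)$, and put
$\cD(\Pi)=\RHom_G(\Pi,C_c^\infty(G))$. There is a morphism $\cD(\Pi)\to\RS(\Pi)$ whose
cone belongs to $\cE$. The cohomology of $\cD(\Pi)$ is admissible and is concentrated in
degrees $0,\dots,r$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemm:retract}, $\Pi$ is compact. The morphism is given by the inclusion
$C_c^\infty(G)\subset\cC(G)$ and Lemma~\ref{lemm:unif}. In view of \eqref{eq:cech}, its
cone belongs to $\cE$ as soon as all the representations $\Ext^i_G(\Pi,\cC_I)$ do.

Fix $I$ and put $\Pi'=\mathrm L(N^-,\Pi)$. This is an object of $D^b_{\rm adm}(L)$ by (d).
It is compact, because $\Ind_{P^-}^G$ commutes with filtered colimits. Put
$E=\Ind_{P^-}^G\cQ$, where the induction is in the second factor. By
Lemma~\ref{lemm:germs} we have $\cC_I=\Ind_P^GE$, where the induction is now in the first
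factor. Evaluation at $1$ and Frobenius reciprocity give a $G$-equivariant map
\[
\Ext^i_G(\Pi,\cC_I)\to\Ind_P^G\Ext^i_G(\Pi,E)=\Ind_P^G\Ext^i_L(\Pi',\cQ).
\]
This map is bijective. Indeed, a continuous section of $G\to G/P$ identifies $\Ind_P^GE$
with $C^\infty(G/P)\otimes E$ as a representation of the second factor, and
$\Ext^i_G(\Pi,-)$ commutes with direct sums.

Let $\mathcal N$ be the kernel of $\cC(L)\to\cQ$. We claim that
$\Ext^*_L(\sigma,\mathcal N)=0$ for every admissible representation $\sigma$ of $L$. Choose
$z\in T$, central in $L$, such that $\langle\alpha,\mu_M(z)\rangle\geq1$ for all
$\alpha\in I$. If $\varphi$ vanishes on $L_R$, then its right translate $z^n\varphi$
vanishes on $L_{R-n}$, and these sets exhaust $L$. Every series
$\sum_{n\geq n_0}c_nz^n\varphi$ with $c_n\in k$ is therefore a finite sum at each point.
Since $z$ is central, the sum has the same bi-invariance as $\varphi$, so it belongs to
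$\mathcal N$. Thus $\mathcal N$ is a vector space over $k((z))$, and every nonzero
polynomial in $z$ acts bijectively on it.

On the other hand, $z$ preserves the finite-dimensional spaces $\sigma^{K_n\cap L}$. The
subrepresentation $\sigma_n$ generated by such a space is killed by a nonzero polynomial
in $z$. The central element $z$ acts in the same way on $\Ext$ groups through either
argument, so $\Ext^*_L(\sigma_n,\mathcal N)=0$. The claim now follows from the exact
sequence
\[
0\to\bigoplus_n\sigma_n\to\bigoplus_n\sigma_n\to\sigma\to0 .
\]

The claim gives $\Ext^*_L(\Pi',\mathcal N)=0$. Using Lemma~\ref{lemm:unif} for $L$, we
obtain
\[
\Ext^i_G(\Pi,\cC_I)\simeq\Ind_P^G\Ext^i_L(\Pi',\cC(L))\simeq\Ind_P^GS^i(\Pi').
\]
By (a), $S^i(\Pi')$ is admissible and vanishes for all but finitely many $i$. So the cone
belongs to $\cE$, and in particular $\cD(\Pi)\in D^b_{\rm adm}(G)$.

Finally, the restriction of $C_c^\infty(G)$ to a compact open subgroup $J$ is a direct sum
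of copies of $C^\infty(J)$. Hence $\Ext^b_G(\Ch_i(\cV),C_c^\infty(G))=0$ for $b>0$. By
Lemma~\ref{lemm:retract}, $H^i\cD(\Pi)$ is a direct summand of
\begin{equation}\label{eq:Hc}
H^i\,\Hom_G\bigl(\Ch_\bullet(\cV),C_c^\infty(G)\bigr),
\end{equation}
which vanishes unless $0\leq i\leq r$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $\Pi$ be an admissible representation of $G$ satisfying $(\mathrm C_r)$, and let $\pi$
be a supersingular subquotient. Then $\dim\pi=r$, and $\mathbf G$ is split of type $A_r$ or
$C_r$. If moreover $\Pi=\pi$, then the map $H^r\cD(\pi)\to S^r(\pi)$ is nonzero.
\end{prop}

\begin{proof}
Let $Y\in D^b_{\rm adm}(G)$ have no cohomology above degree $n$. Then $S^0(Y)$ has a
finite filtration by subquotients of the representations $S^i(H^iY)$, for
$0\leq i\leq n$. By (b),
\begin{equation}\label{eq:S0}
\dim S^0(Y)\leq n .
\end{equation}

Apply $\RS$ to the morphism of Proposition~\ref{prop:compare}. By (a), we obtain a map
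\begin{equation}\label{eq:bidual}
\Pi=S^0(\RS(\Pi))\to S^0(\cD(\Pi)).
\end{equation}
Since $\cE$ is stable under $\RS$, the kernel of this map has no supersingular
subquotient. So $\pi$ is a subquotient of $S^0(\cD(\Pi))$, and $\dim\pi\leq r$ by
\eqref{eq:S0}. Proposition~\ref{prop:dim} now gives the first assertion.

Suppose that $\Pi=\pi$. Then \eqref{eq:bidual} is injective. Both $\cD(\pi)$ and
$\RS(\pi)$ have no cohomology above degree $r$, the latter by (b). If the morphism between
them were zero on $H^r$, it would factor through $Y=\tau_{\leq r-1}\RS(\pi)$. Then $\pi$
would embed in $S^0(Y)$, and \eqref{eq:S0} would give $\dim\pi\leq r-1$, a contradiction.
\end{proof}

\subsection{The case of dimension $r$}

\begin{prop}\label{prop:small}
If $G$ has a supersingular representation $\pi$ satisfying $(\mathrm C_r)$, then
$\mathbf G$ is split, of type $A_r$ with $r\leq6$ or of type $C_r$ with $r\leq3$.
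\end{prop}

\begin{proof}
By Proposition~\ref{prop:upper}, $\mathbf G$ is split of type $A_r$ or $C_r$, and
$\dim\pi=r$. The representation $\pi'=S^r(\pi)$ is admissible, of dimension at most $r$.

Take $\cV$ as in Lemma~\ref{lemm:retract}. To a finitely supported linear form $\xi$ on
$\Ch_i(\cV)$ we attach the map that sends a chain $c$ to the function $g\mapsto\xi(gc)$.
This identifies the complex in \eqref{eq:Hc} with the complex of finitely supported
cochains, whose terms are $\bigoplus_{\dim\tau=i}V_\tau^*$. The last assertion of
Proposition~\ref{prop:upper} therefore provides a nonzero $G$-equivariant map
\[
\bigoplus_{C\text{ a chamber}}V_C^*\to\pi'
\]
that vanishes on coboundaries. Its restriction to $V_C^*$ is a tensor
$w_C\in\pi'\otimes V_C\subset\pi'\otimes\pi$. We have $gw_C=w_{gC}$, so all these tensors are
nonzero. Vanishing on coboundaries means that
\begin{equation}\label{eq:harm}
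\sum_{C\supset\tau}w_C=0\qquad\text{for every simplex $\tau$ of dimension $r-1$.}
\end{equation}

Fix a chamber $C_0$ in the apartment of $T$, and let $I_1$ be its pro-$p$ Iwahori subgroup.
For $x$ in the affine Weyl group, let $\Omega_x=I_1xC_0$ be the set of chambers at Weyl
distance $x$ from $C_0$. It has $p^{\ell(x)}$ elements. Let $s$ be a simple reflection with
$\ell(xs)>\ell(x)$. Then $\Omega_{xs}$ is the disjoint union, over $C\in\Omega_x$, of the sets
of chambers that are $s$-adjacent to $C$ and distinct from $C$. By \eqref{eq:harm} and
induction on the length,
\[
\sum_{C\in\Omega_x}w_C=(-1)^{\ell(x)}w_{C_0}\neq0 .
\]
The $I_1$-equivariant map $k[\Omega_x]\to\pi'\otimes\pi$ given by $C\mapsto w_C$ is thus
injective on $I_1$-invariants. Since $I_1$ is a pro-$p$ group, it is injective.

Let $\lambda$ be a dominant cocharacter of $T$, and let $x$ be the class of $t=\lambda(p)^n$.
Then $\ell(x)=n\langle2\rho,\lambda\rangle$, where $2\rho$ is the sum of the positive roots.
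Choose $a$ such that $w_{C_0}\in\pi'^{K_a}\otimes\pi^{K_a}$. There is an integer $a'$,
independent of $n$, such that $gtK_at^{-1}g^{-1}\supset K_{n'}$ for all $g\in I_1$, where
$n'=n\langle\theta,\lambda\rangle+a'$. So the tensors $w_C$ with $C\in\Omega_x$ all lie in
$\pi'^{K_{n'}}\otimes\pi^{K_{n'}}$. Their linear independence and \eqref{eq:growth} give
$p^{n\langle2\rho,\lambda\rangle}=O(p^{2rn\langle\theta,\lambda\rangle})$, that is,
\[
\langle2\rho,\lambda\rangle\leq2r\langle\theta,\lambda\rangle .
\]
In type $A_r$, take for $\lambda$ a multiple of a middle fundamental coweight. The inequality
becomes $\lfloor(r+1)^2/4\rfloor\leq2r$, so $r\leq6$. In type $C_r$, take a multiple of the
fundamental coweight dual to the long simple root. It becomes $r(r+1)/2\leq2r$, so $r\leq3$.
\end{proof}

\subsection{Proof of Theorems \ref{theo:main}, \ref{theo:sub} and
\ref{theo:dim}}\label{sec:proof}

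We return to a connected reductive group $\mathbf G$ over $F$. Let $\widetilde G$ be the group
of $F$-points of the simply connected cover of its derived group, and let
$\iota:\widetilde G\to G$ be the natural map. The subgroup $G'=Z\iota(\widetilde G)$ is open,
normal and of finite index in $G$.

Let $\Pi$ be a finitely generated admissible representation of $G$. An open subgroup of $Z$
acts trivially on it, so $\Pi|_{\widetilde G}$ is admissible of the same dimension. If $\Pi$ is
of type $\FP_r$, then so is $\Pi|_{\widetilde G}$, by Mackey's formula. If $\pi$ is irreducible
and admissible, then $Z$ acts on it by a character $\zeta$. By Clifford theory,
$\pi|_{\widetilde G}$ is then a finite direct sum of irreducible representations that are
conjugate under $G$. Let $\tilde\pi$ be one of them, so that $\dim\tilde\pi=\dim\pi$.

\begin{lemm}\label{lemm:restr}
If $\pi$ is supersingular, then so is $\tilde\pi$.
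\end{lemm}

\begin{proof}
Otherwise, by (e), $\tilde\pi$ is a subquotient of $\Ind_{\widetilde P}^{\widetilde G}\sigma$,
where $\widetilde P=\iota^{-1}(P)$ for a proper parabolic subgroup $P=LN$, and $\sigma$ is an
irreducible admissible representation of $\widetilde L=\iota^{-1}(L)$. The centre of
$\widetilde G$ acts on $\sigma$ by a character, which must be $\zeta\circ\iota$. So $\sigma$
extends to $L'=Z\iota(\widetilde L)$, with $Z$ acting by $\zeta$. As a representation of $G'$,
$\tilde\pi$ is a subquotient of $\Ind_{L'N}^{G'}\sigma$. Since $\pi$ embeds in
$\Ind_{G'}^G\tilde\pi$, it is a subquotient of $\Ind_P^G(\Ind_{L'}^L\sigma)$. The index of $L'$ in
$L$ is finite, so this contradicts Lemma~\ref{lemm:ss}.
\end{proof}

Suppose first that $\mathbf G^{\rm ad}$ is $F$-simple of $F$-rank $r\geq1$. By Weil restriction,
$\widetilde G$ is the group of $\Qp$-points of a simply connected almost $\Qp$-simple group of
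rank $r$. This group is split only if $F=\Qp$ and $\mathbf G^{\rm ad}$ is split.
Theorem~\ref{theo:dim} follows from Proposition~\ref{prop:dim} applied to $\tilde\pi$.
Theorem~\ref{theo:sub} follows from Lemma~\ref{lemm:restr} and Proposition~\ref{prop:upper}
applied to $\Pi|_{\widetilde G}$.

For Theorem~\ref{theo:main}, write $\widetilde G=G_1\times G_2$, where $G_1$ corresponds to
$\mathbf H$. Let $\pi$ be supersingular of type $\FP_r$. The direct summand $\tilde\pi$ of
$\pi|_{\widetilde G}$ satisfies $(\mathrm C_r)$. Its invariants under an open pro-$p$ subgroup of
$G_2$ form a nonzero admissible representation of $G_1$, which contains an irreducible
subrepresentation $\pi_1$. Since $\End_{G_1}(\pi_1)=k$, evaluation gives an isomorphism
$\pi_1\boxtimes\pi_2\simeq\tilde\pi$, where $\pi_2=\Hom_{G_1}(\pi_1,\tilde\pi)$ is admissible. By
Lemmas~\ref{lemm:restr} and~\ref{lemm:ss}, $\pi_1$ is supersingular.

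For a representation $E$ of $G_1$, the map
\[
\Ext^i_{G_1}(\pi_1,E)\to\Ext^i_{G_1\times G_2}(\pi_1\boxtimes\pi_2,E\boxtimes\pi_2)
\]
has a retraction that is natural in $E$: restrict to $G_1$, then compose with a vector of $\pi_2$
and a linear form that takes the value $1$ on it. Hence $\pi_1$ satisfies $(\mathrm C_r)$.
Proposition~\ref{prop:small}, applied to $G_1$, shows that $F=\Qp$ and that $\mathbf H$ is in the
stated list. This proves Theorem~\ref{theo:main}, and Corollary~\ref{coro:rankone} is its case
$r=1$.\qed

\begin{rema}\label{rema:Hu}
Schraen and Wu assume a central character and do not assume admissibility.
Corollary~\ref{coro:rankone} still implies their statements. Let $\pi$ be a finitely presented
irreducible representation of $\GL_2(F)$ with a central character. Hu's theorem
(\cite[Th\'eor\`eme 1.3]{Hu}, recalled in \cite[\S2.1]{Sc}) says that the Iwahori-stable subspace
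$I^+(\pi,\sigma)\subset\pi$ has a finite-dimensional space of invariants under the integral upper
unipotent matrices. This subspace is therefore an admissible representation of the Iwahori
subgroup. Now $\pi$ is the sum of this subspace and of its translate by an element normalizing the
Iwahori subgroup, so $\pi$ is admissible.
\end{rema}

\end{document}
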